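\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\om}{\Omega}
\newcommand{\e}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Generic domains are QUE]{A generic planar domain is quantum uniquely ergodic}
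\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Complete the space of piecewise smooth closed plane curves in the Lipschitz norm. We prove that for a residual set of the domains bounded by the resulting curves, the Dirichlet Laplacian is quantum uniquely ergodic (QUE). On these domains all quasimodes of width $o(1)$ in frequency equidistribute in phase space, so QUE survives the addition of any bounded potential. Equidistribution up to a prescribed error holds on an open dense set of domains, with a locally uniform frequency threshold. The proof combines a probabilistic construction of polygons in which every billiard trajectory is nearly equidistributed with a stability theorem for semiclassical measures near a polygon.
\end{abstract}

\maketitle

\section{Introduction}
The stationary states of a quantum particle in a planar box $\om$ are the eigenfunctions of the Dirichlet Laplacian. At high energy their distribution in position and momentum is governed by the billiard flow in $\om$. If that flow is ergodic, a density one subsequence of any orthonormal eigenbasis equidistributes. This is the quantum ergodicity theorem of Shnirelman \cite{Sh}, Zelditch \cite{Ze} and Colin de Verdi\`ere \cite{CdV}, which is due for billiards to G\'erard and Leichtnam \cite{GL} and Zelditch and Zworski \cite{ZZ}.

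When no subsequence has to be discarded, one speaks of \emph{quantum unique ergodicity} (QUE). Rudnick and Sarnak \cite{RS} conjectured it for negatively curved manifolds. Lindenstrauss \cite{Li} proved it for Hecke eigenbases on compact arithmetic surfaces, and Anantharaman \cite{An} bounded the entropy of the possible limits in general. For billiards, Hassell \cite{Ha} showed that almost every stadium fails to be QUE, although it is ergodic. Such failures are thought to be exceptional among ergodic billiards, but we know of no published proof of QUE for a Euclidean domain of dimension at least two. See \cite{Sa,No} for surveys.

Chatterjee and Galkowski \cite{CG} showed that a Dirichlet Laplacian becomes QUE after an arbitrarily small nonlocal perturbation of the operator. They asked whether one could perturb the domain instead, and whether a generic perturbation would do.

Our main result (Theorem \ref{main}) answers both questions in the plane, for perturbations that are small in the Lipschitz norm. In the closure of the piecewise smooth domains for this norm, \emph{the Dirichlet Laplacian of a generic domain is QUE}. Here `generic' is meant in the sense of Baire, and no dynamical hypothesis is imposed.

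Genericity is a different matter from density. A category argument normally controls an infinite sequence of finite portions of the spectrum, because an arbitrarily small deformation can completely change the high eigenfunctions. To control the whole spectrum we need open sets of domains on which \emph{all} high eigenfunctions are nearly equidistributed. Theorem \ref{openthm} shows that such open sets exist and that their union is dense.

\section{Results}
\subsection{Definitions}
Fix a finite disjoint union of circles $\mathbb{T}$. Let $\mathcal{X}$ be the closure of the continuous piecewise affine maps $\gamma:\mathbb{T}\to\rr^2$ in the norm
\[
\|\gamma\|_{W^{1,\infty}}=\|\gamma\|_{L^\infty}+\|\dot\gamma\|_{L^\infty}.
\]
This Banach space is also the closure of the piecewise smooth maps. It consists of the Lipschitz maps whose derivative has one-sided limits at every point.

Let $\cD\subset\mathcal{X}$ be the set of bi-Lipschitz embeddings whose image is the boundary of a bounded connected open set $\om_\gamma$. It is open in $\mathcal{X}$ (see Section \ref{deform}), so it is a Baire space. Every bounded piecewise $C^1$ Lipschitz domain is of the form $\om_\gamma$ for a suitable $\mathbb{T}$.

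If $\gamma\in\cD$ is piecewise affine, we call $P=\om_\gamma$ a \emph{polygon}. Its sides are closed segments and its angles lie in $(0,2\pi)\setminus\{\pi\}$. For a side $e$ we write $n_e$ for the outward unit normal and $R_e\xi=\xi-2(\xi\cdot n_e)n_e$.

The \emph{Liouville measure} $\cL_\om$ is the normalized product of area on $\om$ and arc length on $S^1$. We write $\cL_\om(a)=\int a\,d\cL_\om$.

\subsection{Semiclassical measures}
Functions on a domain are extended by zero to $\rr^2$, and $\|\cdot\|$ is the $L^2$ norm. A \emph{quasimode sequence} on domains $\om_k$ consists of numbers $h_k\to0^+$ and functions $u_k\in H^1_0(\om_k)$ with
\begin{equation}\label{quasi}
\|u_k\|=1,\qquad \|(h_k^2\Delta+1)u_k\|_{L^2(\om_k)}=o(h_k).
\end{equation}
After passing to a subsequence, there is a positive measure $\mu$ on $\rr^2\times\rr^2$ such that
\[
\la\Op_{h_k}(a)u_k,u_k\ra\to\int a\,d\mu\qquad\text{for all }a\in C_c^\infty(\rr^4),
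\]
where $\Op_h$ is the Weyl quantization \cite[Chapter 5]{Zw}. Any such $\mu$ is called a \emph{semiclassical measure} of the sequence.

\subsection{QUE domains}
\begin{defn}
A domain $\om$ is \emph{strongly QUE} if $\cL_\om$ is the only semiclassical measure of quasimode sequences on $\om$.
\end{defn}
A strongly QUE domain is QUE, for every choice of eigenbasis. The definition asks for more: it also covers all normalized linear combinations of eigenfunctions with frequencies in a window $[\lambda,\lambda+o(1)]$.

\subsection{The main result}
\begin{thm}\label{main}
The set of $\gamma\in\cD$ for which $\om_\gamma$ is strongly QUE contains a dense $G_\delta$ subset of $\cD$.
\end{thm}

In terms of the homogeneous pseudodifferential operators used in \cite{CG}, we obtain the following.

\begin{cor}\label{cor}
For $\gamma$ in a dense $G_\delta$ subset of $\cD$, the following holds for every real $W\in L^\infty(\om_\gamma)$, and in particular for $W=0$. If $u_k$ are normalized Dirichlet eigenfunctions of $-\Delta+W$ on $\om_\gamma$ with eigenvalues tending to infinity, then
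\[
\la Au_k,u_k\ra\to\int\sigma(A)\,d\cL_{\om_\gamma}
\]
for every classical pseudodifferential operator $A$ of order zero on $\rr^2$.
\end{cor}

\begin{remark}
The theorem concerns planar domains and the Dirichlet condition, and it does not exhibit an explicit domain. Corners are essential to the proof. We make no claim about the closed subspace of $C^1$ boundaries or about stronger topologies.
\end{remark}

\subsection{Additional results}
Theorem \ref{main} is a consequence of the next statement, which is uniform in both the frequency and the domain.

\begin{thm}\label{openthm}
Let $a_1,\dots,a_J\in C_c^\infty(\rr^4)$ be real and let $\e>0$. There is an open dense set of $\gamma_0\in\cD$ for which some $\kappa>0$ has the following property. If $\gamma\in\cD$, $h>0$ and $u\in H^1_0(\om_\gamma)$ satisfy
\[
\|\gamma-\gamma_0\|_{W^{1,\infty}}<\kappa,\quad h<\kappa,\quad\|u\|=1,\quad\|(h^2\Delta+1)u\|_{L^2(\om_\gamma)}\le\kappa h,
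\]
then $|\la\Op_h(a_i)u,u\ra-\cL_{\om_\gamma}(a_i)|<\e$ for all $i$.
\end{thm}

In particular, there are ordinary polygons all of whose quantum limits are as close to Liouville measure as we please.

Theorem \ref{openthm} has a classical half and a quantum half. Both are stated in terms of trajectories that may pass through vertices.

\begin{defn}
A reflection $\xi\mapsto R_e\xi$ is \emph{allowed} at $x$ if $x\in e$ and $\xi\cdot n_e>0$. A \emph{broken ray} in a polygon $P$ is a unit speed piecewise linear path $x:[0,\infty)\to\overline P$ whose velocity changes only by finite successions of allowed reflections. The list of reflections is part of the ray. For real $a\in C(\rr^2\times S^1)$, put
\[
M_P(a)=\sup_{\text{broken rays}}\ \limsup_{t\to\infty}\frac1t\int_0^ta(x(s),\dot x(s))\,ds.
\]
\end{defn}
Away from the vertices a broken ray is an ordinary billiard trajectory. At a vertex it has finitely many continuations.

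\begin{thm}\label{classical}
Let $a_1,\dots,a_J\in C(\rr^2\times S^1)$ be real and let $\e>0$. The polygons $P$ such that $M_P(a_i)\le\cL_P(a_i)+\e$ for all $i$ are dense in $\cD$.
\end{thm}

\begin{thm}\label{stable}
Let $P$ be a polygon and let $\Phi_k:\rr^2\to\rr^2$ satisfy $\|\Phi_k-\mathrm{id}\|_{W^{1,\infty}}\to0$. Let $\mu$ be a semiclassical measure of a quasimode sequence on the domains $\Phi_k(P)$. Then $\mu$ is a probability measure on $\overline P\times S^1$, and $\int a\,d\mu\le M_P(a)$ for every real continuous $a$.
\end{thm}

No relation between $\Phi_k$ and $h_k$ is assumed. The boundary may move by many wavelengths, and it may be rough at the scale of one wavelength.

\subsection{Comparison with previous results}
The operators of \cite{CG} are built by randomly rotating blocks of eigenfunctions. That method works in every dimension, but it does not produce a differential operator. Morin and Rivi\`ere \cite{MoR} proved QUE for magnetic Laplacians on the torus. There the mechanism is the rotation of the momentum by the magnetic field.

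For polygons, Kerckhoff, Masur and Smillie \cite{KMS} proved by a category argument that the billiard flow is generically ergodic. The preprint \cite{OA} treats all triangles with an irrational angle. By \cite{ZZ}, ergodicity gives equidistribution along a density one subsequence. The theorem of Marklof and Rudnick \cite{MR2} on rational polygons also allows an exceptional subsequence. For the full sequence, Hassell, Hillairet and Marzuola \cite{HHM} bounded from below the mass near the vertices.

Deducing QUE from the equidistribution of all classical orbits is an idea used by Marklof and Rudnick \cite{MR1} for parabolic maps. It is not available for a single polygon with a periodic orbit, and according to Forni \cite{Fo} every polygon has one. Theorem \ref{classical} is an approximate substitute. Its proof uses random billiards with microstructure, as studied by Feres \cite{Fe}; see also \cite{CPSV}. In those models the wall is resampled at each collision, whereas we need a single wall that works for every trajectory.

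Diffraction by a fixed cone is well understood \cite{CT,BW,Hi}, and the weakness of diffracted waves is the principle behind Theorem \ref{stable}. Our use of Rellich identities and boundary measures goes back to \cite{GL}. Burq, Dehman and Le Rousseau \cite{BDL} used defect measures with varying coefficients to prove that observability is stable under Lipschitz perturbations of a metric.

\subsection{Outline of the proof and organization of the paper}
To prove Theorem \ref{classical}, we cut $N$ shallow triangular grooves with independent random slopes into each side of a polygon. As long as a trajectory meets new grooves, it follows a Markov chain whose averages converge to Liouville measure with exponential tails (Section \ref{grooves}). Unfolded trajectories separate only linearly, so a union bound over all trajectories costs only a power of $N$. Trajectories that keep returning to the same grooves are excluded by the Lov\'asz local lemma (Section \ref{construction}).

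To prove Theorem \ref{stable}, we compute the distribution $\xi\cdot\partial_x\mu$. It is a sum of specular reflection terms on the closed sides and diffraction terms at the vertices. The diffraction terms are absolutely continuous in the direction variable. On the other hand, recurrence forces the flux of $\mu$ through a vertex to be atomic. Comparing atoms removes the diffraction terms and leaves a measure carried by broken rays.

Section \ref{prelim} collects preliminaries. Section \ref{quantum} proves Theorems \ref{stable}, \ref{openthm} and \ref{main}. The formula for $\xi\cdot\partial_x\mu$ is proved in Appendix \ref{app}.

\section{Preliminaries}\label{prelim}
The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the parameters $N$ and $k$ that tend to infinity.

\subsection{Deformations}\label{deform}
Let $\gamma\in\cD$ and $\tilde\gamma\in\mathcal{X}$. The map $(\tilde\gamma-\gamma)\circ\gamma^{-1}$ on $\partial\om_\gamma$ has supremum and Lipschitz constant at most $C_\gamma\|\tilde\gamma-\gamma\|_{W^{1,\infty}}$. Extend it to a map $w$ on $\rr^2$ with comparable bounds. If $\tilde\gamma$ is close to $\gamma$, then $\Phi=\mathrm{id}+w$ is a bi-Lipschitz homeomorphism of the plane. Hence $\tilde\gamma\in\cD$ and $\om_{\tilde\gamma}=\Phi(\om_\gamma)$. Thus $\cD$ is open and polygons are dense in it. Moreover, Theorem \ref{stable} applies to any sequence in $\cD$ that converges to a polygon.

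\subsection{Reflections near a vertex}
\begin{lmm}\label{bounded}
Let $e,e'$ be adjacent sides. A sequence of unit vectors in which each term is obtained from the previous one by an allowed reflection in $e$ or $e'$ has bounded length.
\end{lmm}
\begin{proof}
The two sides must alternate. Let $\xi$ be the vector between two consecutive reflections. Together they decrease the scalar product with $n_e+n_{e'}$ by
\[
2(1+n_e\cdot n_{e'})(|\xi\cdot n_e|+|\xi\cdot n_{e'}|)\ge c.\qedhere
\]
\end{proof}
A small disc meets at most two sides, and these are adjacent. So in a fixed polygon the number of reflections per unit time is bounded.

\subsection{The local lemma}
We use the following form of the Lov\'asz local lemma \cite{EL}. It follows from \cite[Lemma 5.1.1]{AS} by taking the weights to be twice the probabilities.

\begin{lmm}\label{lll}
Consider finitely many events, each determined by a subset of a family of independent random variables. Suppose that for each event $E$, the probabilities of the events sharing a variable with $E$, including $E$ itself, add up to at most $1/4$. Then with positive probability none of the events occurs.
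\end{lmm}

\subsection{The Rellich identity}
Let $U$ be a bounded Lipschitz domain and let $v\in H^1_0(U)$ have $r=(\Delta+1)v\in L^2(U)$. Then $\partial_nv\in L^2(\partial U)$, and for every smooth real vector field $X$,
\begin{equation}\label{rellich}
\begin{split}
\int_{\partial U}(X\cdot n)|\partial_nv|^2dS={}&2\re\int_U\sum_{i,j}\partial_iX_j\,\partial_i\bar v\,\partial_jv-\frac12\int_U(\Delta\dv X)|v|^2\\
&+\re\int_U\bar r\,\bigl(2X\cdot\nabla v+(\dv X)v\bigr).
\end{split}
\end{equation}
See \cite[Chapter 5]{Ne} for the regularity of $\partial_nv$, and \cite{CD} for the density theorem that justifies the integration by parts on Lipschitz domains.

\section{Polygons with random grooves}\label{grooves}
\subsection{The base polygon}
Given a polygon $P$ and a small $\rho>0$, let $I_e$ be the closed segment obtained by removing a piece of length $\rho$ from each end of the side $e$. Put $I=\bigcup_eI_e$. A \emph{chord} is an open segment in $P$ whose endpoints lie in the interiors of two sides.

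\begin{lmm}\label{base}
For a dense set of polygons $P$, the following hold for all small $\rho$.
\begin{enumerate}[\upshape(i)]
\item There is $n_0$ such that no piece of a broken ray in $P$ has $n_0$ consecutive reflections all within distance $\rho$ of the vertices.
\item Join $e$ to $e'$ if a chord joins the interiors of $I_e$ and $I_{e'}$. The resulting graph on the sides is connected.
\end{enumerate}
\end{lmm}
\begin{proof}
At each vertex $V$ choose a side $e$, and for every other vertex $A$ let $\phi_A$ be the angle from $e$ to $A-V$. One of these angles is zero. For almost every position of the vertices, the remaining angles and $\pi$ are linearly independent over $\mathbb{Q}$, at every $V$. Take such a polygon. The two reflections at $V$ act on angles by $\phi\mapsto-\phi$ and $\phi\mapsto2\alpha-\phi$, where $\alpha$ is one of the $\phi_A$.

Group a sequence of reflections near the vertices into maximal runs near a single vertex. Runs have bounded length by Lemma \ref{bounded}. Suppose that three consecutive runs occur for arbitrarily small $\rho$. Along a subsequence they are near fixed vertices $A,V,B$, and the reflections in the middle run are fixed. In the limit,
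\[
\phi_B=\pm(\phi_A+\pi)+2l\alpha+2l'\pi
\]
with integers $l,l'$. The coefficient of $\pi$ is odd, a contradiction. This proves (i).

For (ii), it suffices to show that the graph defined by all chords is connected, since finitely many chords then connect it. Colour each chord by its component in that graph. Let $z\in P$ lie on no line through two vertices. As a chord through $z$ rotates, only one of its endpoints changes side at a time. So all chords through $z$ have the same colour. Two such points in a disc contained in $P$ share chords with a suitable third one, so they have the same colour. Since $P$ is connected, there is only one colour, and every side has a chord through such a point.
\end{proof}

\subsection{Grooves, visits and flights}
Fix $P$ and $\rho$ as in Lemma \ref{base}, and fix a small $\delta\in(0,10^{-2})$. Constants may depend on these choices.

Divide each $I_e$ into $N$ equal closed intervals, called \emph{openings}. To the opening with index $j$ attach a closed triangle $G_j$ outside $P$, called a \emph{groove}. Its two other sides are its \emph{facets}. All base angles of all grooves are independent and uniform on $[\delta,2\delta]$. For large $N$, the interior $P'$ of $\overline P\cup\bigcup_jG_j$ is a polygon. Its sides are the facets and the end pieces of the sides of $P$, which we call \emph{flat} sides. Its distance from $P$ in $\cD$ is at most $C_P\delta$, with $C_P$ independent of $\delta$ and $N$.

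We decompose broken rays of $P'$ into pieces of two kinds.
\begin{itemize}
\item A \emph{visit} to $G_j$ is a piece contained in $G_j$ that begins and ends on its opening and whose first reflection is in a facet of $G_j$. It may have length zero.
\item A \emph{flight} is a piece of positive length contained in $\overline P$ that begins and ends on $I$. It has no reflection at its initial point, and all its reflections are in flat sides.
\end{itemize}
By Lemma \ref{base}, flights have bounded length and boundedly many reflections. Since $I_e$ is at positive distance from the other sides of $P$,
\begin{equation}\label{long}
\text{a flight either starts parallel to its side or has length at least }c.
\end{equation}

\begin{lmm}\label{parse}
A visit uses each of the four sides of $P'$ that meet $G_j$ at most once. After an initial piece, every broken ray of $P'$ is an infinite alternating sequence of visits and flights.
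\end{lmm}
\begin{proof}
Make the opening horizontal, with $P$ above it. By symmetry assume that the velocity has angle $\theta\in[-\pi/2,\pi/2]$ with the rightward direction. The four sides have inclinations $\sigma\in[-2\delta,2\delta]$. A reflection is allowed only if $\theta<\sigma$, and it replaces $\theta$ by $2\sigma-\theta>\sigma$. Hence both $\theta$ and the inclinations of the sides used increase strictly. This proves the first claim.

A ray that enters $G_j\setminus\overline P$ from $\overline P$ next reflects in a facet of $G_j$. By Lemma \ref{base}, every ray therefore has infinitely many facet reflections. Follow the ray from such a reflection until it leaves $G_j$. We claim that it leaves with $\theta\ge0$. Otherwise it has been descending ever since that reflection. As it leaves at the level of the opening, the reflection took place at the exit point, which must be the right endpoint. But a reflection in the right facet makes $\theta>0$. So the ray continues in $\overline P$ for a positive time, and it performs a flight until the next visit begins.
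\end{proof}

The \emph{word} $w$ of a piece is the list of sides in which it reflects. Let $R_w$ be the corresponding composition of affine reflections. A piece that starts along the oriented line $\ell$ ends along $R_w\ell$. For each $j$, only boundedly many words can belong to a visit to $G_j$ followed by a flight.

We measure the distance between oriented lines by their directions and their signed distances from the origin. For a word of length $n$, the map $R_w$ expands this distance by a factor at most $C(1+n)$, because $|R_w(0)|\le Cn$.

Let $w$ be a nonempty initial part of the word of a visit followed by a flight. The line of its first facet passes through an endpoint $A$ of the opening and depends only on the base angle $s$ of that facet. No other reflection in $w$ depends on $s$. Thus, when all other angles are fixed,
\begin{equation}\label{pivot}
\begin{gathered}
R_w\ell\text{ has direction }\pm2s+\text{const}\\
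\text{and constant signed distance from the fixed point }R_wA.
\end{gathered}
\end{equation}
Suppose that $\ell$ passes within $C/N$ of $G_j$, and let $X$ be a point independent of $s$. Its signed distance from $R_w\ell$ has the form $d_0+d\cos(2s+\phi)$, with $|d_0|\le C/N$ and $d=|X-R_wA|$. Therefore
\begin{equation}\label{hit}
\pp(\dist(X,R_w\ell)\le t)\le
\begin{cases}Ct&\text{if }d\ge c,\\ C(Nt)^{1/2}&\text{if }d\ge c/N.\end{cases}
\end{equation}
If the piece ends within $C/N$ of $X$, then $d$ equals its length up to $O(1/N)$.

\begin{lmm}\label{nosplit}
Let $t\ge0$, and suppose that every oriented line within distance $t$ of $\ell$ enters $G_j$ through the interior of its opening. Follow the billiard trajectories along these lines until they have left $G_j$ and reached $I$ again. With probability at least $1-C(Nt)^{1/2}$, none of them meets a vertex of $P'$. In that case they all have the same word and reach the same opening.
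\end{lmm}
\begin{proof}
We may assume $Nt\le1$. If one of the trajectories meets a first vertex $X$ after the word $w$, then $\dist(X,R_w\ell)\le Ct$. If this happens after it has left $G_j$, it has travelled a distance at least $c$. There are $O(N)$ choices of $(w,X)$, so by \eqref{hit} this case has probability at most $CNt$.

Let $A,B$ be the endpoints of the opening and $Z$ the third vertex of $G_j$. The incoming lines avoid $A$ and $B$. The point $Z$ has density at most $CN^2$ on a set of diameter $C/N$, so they avoid $Z$ except with probability $CNt$. A reflection in $AZ$ preserves the distances from a line to $A$ and to $Z$. So after it only $B$ has to be avoided. After a further reflection in $ZB$, only $A$ has to be avoided. In both cases $d\ge c/N$, and \eqref{hit} applies. The other order of the facets is symmetric.

If no vertex is met, the word and the final opening are locally constant on a connected set of lines.
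\end{proof}

\subsection{The Markov chain}
Let $Y$ be the set of $(x,\xi)$ with $x$ interior to an opening and $\xi\in S^1$ pointing out of $P$. Starting from $y\in Y$, pass through a groove with freshly sampled angles and continue to the next arrival at $I$. By Lemma \ref{nosplit} with $t=0$, this defines a Markov kernel $K$ on $Y$. Let $\fm$ and $\fm^+$ be the probability measures proportional to $|\xi\cdot n|\,dx\,d\xi$ on the outward and inward unit vectors over $I$. They do not depend on $N$.

\begin{lmm}\label{ld}
Let $\psi\in C(I\times S^1)$ be real with $\int\psi\,d\fm<0$. There are $t,c,C>0$ such that for all large $N$, all $y\in Y$ and all $n$, the chain $(y_l)$ started at $y$ satisfies
\[
\ee\exp\Bigl(t\sum_{l=1}^n\psi(y_l)\Bigr)\le Ce^{-cn}.
\]
\end{lmm}
\begin{proof}
It suffices to find $m$ with $\sum_{l=1}^mK^l\psi\le-1$ on $Y$ for all large $N$. Indeed, for small $t$ the exponential moment over $m$ steps is then at most $1-t/2$, and the Markov property finishes the proof.

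If there is no such $m$, there are $m_i,N_i\to\infty$ and starting points $y^{(i)}$ such that
\[
\nu_i=\frac1{m_i}\sum_{l=1}^{m_i}K^l(y^{(i)},\cdot)
\]
converges weakly to a measure $\nu$ with $\int\psi\,d\nu\ge0$. We show that $\nu=\fm$.

\emph{Step 1: position within an opening.} Let $u\in\rr/\mathbb{Z}$ be the relative position of $x$ in its opening. Fix $y$, a word, the side of arrival, and the base angle that does not belong to the first facet. The set of values of the other angle $s$ that produce these data is semialgebraic in $\tan s$, of complexity independent of $N$. So it is a union of boundedly many intervals.

By \eqref{long} and \eqref{pivot}, on each interval $s$ and the arrival direction $\xi$ are smooth functions of the arrival point $x$, with bounded derivatives, and $s$ is monotone in $x$. Hence $x$ has density at most $C$ under $K(y,\cdot)$. Integration by parts in $x$ also gives, uniformly in $y$,
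\[
\int g(x,\xi)e^{2\pi iqu}\,dK(y,\cdot)=O(1/N)\qquad(g\in C^1,\ q\in\mathbb{Z}\setminus\{0\}).
\]
Thus the law of $(x,\xi,u)$ under $\nu_i$ tends to $\nu\otimes du$.

\emph{Step 2: stationarity.} Let $\nu_i^+$ be the law of the vector that leaves the groove when the entering vector has law $\nu_i$. We may assume that $\nu_i^+\to\nu^+$. The groove moves $x$ by $O(1/N)$, and by \eqref{pivot} the exit direction has conditional density at most $C$. So $\nu^+\le C\,dx\,d\xi$.

Let $F$ be the flight map from inward to outward vectors over $I$. It does not depend on $N$. It is continuous and invertible almost everywhere, and it takes $\fm^+$ to $\fm$. The total variation of $F_*\nu_i^+-\nu_i$ is at most $2/m_i$, so $F_*\nu^+=\nu$. We can therefore write $\nu=f\fm$ and $\nu^+=f^+\fm^+$, with $f^+=f\circ F$.

On each side, the exit direction is an almost everywhere continuous function $\Theta(\xi,u,s,s')$, independent of $N$, where $s,s'$ are the base angles. By Step 1, $\nu^+$ is the law of $(x,\Theta)$ when $(x,\xi)$ has law $\nu$ and $u,s,s'$ are independent and uniform. The same operation takes $\fm$ to $\fm^+$, because the billiard in a groove preserves flux.

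\emph{Step 3: uniqueness.} By the last paragraph, $f^+$ is the conditional expectation of $f$ given $(x,\Theta)$, when $(x,\xi)$ has law $\fm$. Since $f^+=f\circ F$, the two functions have the same distribution. Equality in Jensen's inequality for $z\mapsto\sqrt{1+z^2}$ now gives
\[
f(x,\xi)=f^+(x,\Theta(\xi,u,s,s'))\quad\text{almost everywhere.}
\]
Near any outward direction there is an open set of $(\xi,u,s,s')$ on which the word of the visit is constant. There, by \eqref{pivot}, $\xi$ and $\Theta$ can be varied independently. It follows that $f(x,\cdot)$ is locally constant up to null sets. Hence $f$ and $f^+$ are one and the same function of $x$.

This function takes equal values at the two ends of almost every flight. Near a flight that meets no vertex and no endpoint of $I$, the two ends can be varied independently. So $f$ is constant on each $I_e$. By Lemma \ref{base}(ii) it is constant on $I$.
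\end{proof}

\section{Construction of the polygon}\label{construction}
We keep the notation of Section \ref{grooves} and set
\[
\eta=N^{-11/10},\qquad p=(N\eta)^{1/2}=N^{-1/20},\qquad T=\lceil(\log N)^2\rceil.
\]

\subsection{Counting nearby rays}
A \emph{state} is a pair $(j,\ell)$ of a groove and an oriented line. It is \emph{safe} if every line within distance $\eta$ of $\ell$ enters $G_j$ through the interior of its opening. A safe state determines a point of $Y$.

A \emph{child} of $(j,\ell)$ is a pair $(w,j')$ with the following property. Some visit to $G_j$, starting along a line within distance $\eta$ of $\ell$, is followed by a flight to the opening $j'$, and the word of the two together is $w$. The state of this child is $(j',R_w\ell)$. The set of children depends only on the angles of $G_j$ and of the adjacent grooves. All events considered below are semialgebraic in the tangents of the angles, and hence measurable.

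\begin{lmm}\label{children}
The following bounds are uniform in the state $(j,\ell)$.
\begin{enumerate}[\upshape(i)]
\item The expected number of children with a given $j'$ is at most $C/N$.
\item The expected number of children with unsafe state is at most $Cp$.
\item If $(j,\ell)$ is safe, the expected number of children other than the one given by the billiard trajectory along $\ell$ is at most $Cp$.
\end{enumerate}
\end{lmm}
\begin{proof}
There are no children unless $\ell$ passes within $C/N$ of $G_j$. Fix $(w,j')$. By \eqref{pivot}, the probability that it is a child through a flight that starts parallel to its side is at most $C\eta$. By \eqref{long}, all other flights have length at least $c$.

For a child, $R_w\ell$ passes within $C/N$ of the midpoint of the opening $j'$. So \eqref{hit} gives (i). For an unsafe child, $R_w\ell$ passes within $C\eta$ of an endpoint of that opening. Indeed, otherwise the last segment of the flight crosses the interior of the opening out of $P$, and so do all lines within distance $\eta$ of $R_w\ell$. Summing \eqref{hit} over $(w,j')$ gives the bound $CN\eta\le Cp$ in (ii).

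A line crosses each $I_e$ transversally at most once, so there are never more than $C$ safe children. Now (iii) follows from (ii) and Lemma \ref{nosplit}.
\end{proof}

Let $\cM$ be the mean offspring kernel. That is, $\cM g(j,\ell)$ is the expected sum of $g$ over the states of the children of $(j,\ell)$. We evaluate a function on $I\times S^1$ at a state by using the midpoint of the opening and the direction of the line.

\begin{lmm}\label{mean}
For large $N$ we have $\cM^n1\le C$ for all $n\le T^2$. If $\psi$ and $t$ are as in Lemma \ref{ld}, then also $(\cM e^{t\psi})^T1\le Ce^{-cT}$.
\end{lmm}
\begin{proof}
Write $\cM=\cM_0+\cS+\cE$ as follows. The kernel $\cM_0$ counts the billiard child of a safe state, when that child is safe. The kernel $\cS$ counts the safe children of unsafe states, and $\cE$ counts all other children. Then $\cM_0\le K$, and Lemma \ref{children} gives $\cS1\le C$ and $\cE1\le Cp$.

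Expand $\cM^n$, with the factors in chronological order. Both $\cM_0$ and $\cS$ lead only to safe states, where $\cS$ vanishes. So in a nonzero product, every factor $\cS$ either comes first or directly follows a factor $\cE$. There are thus at most $2^{r+1}\binom nr$ nonzero products with $r$ factors $\cE$. Each has at most $r+1$ factors $\cS$ and at most $2r+2$ runs of factors $\cM_0$. Summing over $r$ gives $\cM^n1\le C(1+Cp)^n\le C$.

For the second bound, apply Lemma \ref{ld} to each run. Evaluating $\psi$ at midpoints changes it by $o(1)$. We obtain the bound $Ce^{-cT+o(T)}(1+Cp)^T$.
\end{proof}

\subsection{Proof of Theorem \ref{classical}}
Since $\delta$ is arbitrarily small, it is enough to find the required polygon among the $P'$. We have $\cL_{P'}\to\cL_P$ as $N\to\infty$. After subtracting $\cL_P(a_i)+\e/2$ from $a_i$, we may therefore assume that $\cL_P(a_i)<0$. Our goal is then to arrange that $M_{P'}(a_i)\le0$ for all $i$.

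\emph{Step 1: reduction to sums.} For $\fm$-almost every $y$ there is exactly one flight ending with the vector $y$, and it depends continuously on $y$ nearby. By Lemma \ref{base}(i), these flights fill $P\times S^1$ up to a null set. So the $\fm$-average of the integral of $a_i$ along the flight is a positive multiple of $\cL_P(a_i)$. The integrals along all flights are bounded. Approximating from above, we find $c_1>0$ and $\psi_i\in C(I\times S^1)$, independent of $N$, such that $\int\psi_i\,d\fm<0$ and
\begin{equation}\label{major}
\int_{\text{flight}}a_i\le\psi_i(y)-c_1\quad\text{for every flight ending with the vector }y.
\end{equation}

\emph{Step 2: the forbidden events.} Call two grooves \emph{close} if they lie on the same side of $P$ and their positions along it differ by at most two. A sequence of grooves is \emph{fresh} if no two of its terms are close.

A \emph{segment} with itinerary $\mathbf j=(j_0,\dots,j_{m+1})$ consists of a flight from the opening $j_0$ to the opening $j_1$, followed, for $n=1,\dots,m$, by a visit to $G_{j_n}$ and a flight to the opening $j_{n+1}$. Let $y_n$ be its vector of arrival at $j_n$. To itineraries with $(j_1,\dots,j_m)$ fresh we attach the following events.
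\begin{enumerate}[(A)]
\item If $1\le m<T^2$, and each of $j_0$ and $j_{m+1}$ is close to one of $j_1,\dots,j_m$: the event that a segment with itinerary $\mathbf j$ exists.
\item If $m=T$: the event that some segment with itinerary $\mathbf j$ has $\sum_{n=1}^T\psi_i(y_n)\ge0$ for some $i$.
\end{enumerate}
Each event depends only on the angles of $j_1,\dots,j_m$ and their neighbours, hence on at most $3T^2$ grooves.

\emph{Step 3: their probabilities.} Given $j_0$, choose an auxiliary oriented line $\ell_0$ uniformly among those passing within $C/N$ of the midpoint of the opening $j_0$. Define its children as before, but using a single flight from that opening and no visit. The direction of $\ell_0$ is uniform. So by \eqref{long}, the bound of Lemma \ref{children}(i) holds for these children too. A \emph{branch} is a sequence of successive children starting from $\ell_0$.

Suppose that a segment with $m\le T^2$ exists and that $\ell_0$ is within $\eta T^{-3}$ of its initial line. Its words expand distances between lines by at most $CT^2$, so they form a branch. The set of such $\ell_0$ has probability at least $cN\eta^2T^{-6}$. Hence
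\begin{equation}\label{first}
\pp(\text{a segment with itinerary $\mathbf j$ exists})\le CT^6N^{6/5}\,\ee B_{\mathbf j},
\end{equation}
where $B_{\mathbf j}$ is the number of branches with itinerary $\mathbf j$. Along a fresh sequence the successive steps use disjoint sets of angles. So $\ee B_{\mathbf j}$ is computed by iterating $\cM$.

For (B), we need only count branches whose states satisfy $\sum_{n=1}^T\psi_i\ge-o(T)$ for some $i$. By Lemma \ref{mean} and Markov's inequality, the probabilities of all events (B) add up to at most $N^Ce^{-cT}$. This is less than $N^{-1}$ for large $N$.

Next fix a groove $j_*$ and consider the events (A) that depend on it. For each of them there are $n,n'\le m$ such that $j_n$ is close to $j_0$ and $j_{n'}$ is close to $j_*$. In addition, $j_{m+1}$ is close to an earlier groove. Fix $m,n,n'$. Each of these three conditions confines one step to a set of at most $5T^2$ grooves determined by the past. By Lemma \ref{children}(i), that step contributes a factor $CT^2/N$. By Lemma \ref{mean}, the intervening stretches contribute bounded factors.

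If $n\ne n'$, there are three confined steps and $CN$ choices of $j_0$. If $n=n'$, there are two confined steps and boundedly many choices of $j_0$. In both cases the expected number of branches is at most $CT^6N^{-2}$. By \eqref{first}, the events (A) that depend on $j_*$ have total probability at most $T^CN^{-4/5}$.

For large $N$, Lemma \ref{lll} therefore gives a choice of angles for which no event (A) or (B) occurs. Fix this choice.

\emph{Step 4: averages along a ray.} Take any broken ray of $P'$. By Lemma \ref{parse} it has an infinite sequence of visits, with grooves $j_1,j_2,\dots$ and arrival vectors $y_1,y_2,\dots$. Divide the indices, from left to right, into fresh blocks that cannot be extended to the right.

We claim that two consecutive blocks have total length at least $T^2$. Extend the second block to the left for as long as it stays fresh. Its first groove is close to a groove of the first block, so the extension stops before it covers that block. The result is a fresh sequence that can be extended in neither direction. Since no event (A) occurs, it has length at least $T^2$. This proves the claim.

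Cut each block into pieces of length $T$ and a remainder of length less than $T$. Since no event (B) occurs, the sum of $\psi_i$ over each piece is negative. The remainders have upper density at most $2/T$. Thus
\[
\limsup_{n\to\infty}\frac1n\sum_{l=1}^n\psi_i(y_l)\le\frac CT.
\]
Each visit lasts for a time $O(1/N)$. If $N$ is so large that $C/T+C/N<c_1$, then \eqref{major} shows that $\int_0^ta_i$ is bounded above along the ray. Hence $M_{P'}(a_i)\le0$.\qed

\section{From broken rays to eigenfunctions}\label{quantum}
Call a real $b\in C^\infty(S^1)$ \emph{admissible} if it is constant near each direction parallel to a side of $P$. Admissible functions are dense among the real continuous functions on $S^1$. The following balance law is proved in Appendix \ref{app}.

\begin{thm}\label{balance}
In the setting of Theorem \ref{stable}, $\mu$ is a probability measure on $\overline P\times S^1$ that gives no mass to the vertices. There are positive Radon measures $q_e$ on $e\times\{\xi\in S^1:\xi\cdot n_e>0\}$ and real functions $\varrho_V\in L^1(S^1)$, indexed by the sides and the vertices, such that
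\begin{equation}\label{law}
\int\xi\cdot\partial_xa\,d\mu=\sum_e\int\bigl(a(x,\xi)-a(x,R_e\xi)\bigr)\,dq_e+\sum_V\int_{S^1}a(V,\xi)\varrho_V(\xi)\,d\xi
\end{equation}
whenever $a(x,\xi)=\varphi(x)b(\xi)$ with $\varphi\in C_c^\infty(\rr^2)$ and $b$ admissible.
\end{thm}

The measure $q_e$ may charge the endpoints of $e$. The integral against $q_e$ converges because $b-b\circ R_e$ vanishes near the directions parallel to $e$.

\begin{proof}[Proof of Theorem \ref{stable}]
\emph{Step 1: invariance away from the vertices.} Glue two copies of $P$ along their sides and remove the vertices. This gives a flat surface. Let $\tilde\mu$ be the sum of the two copies of $\mu$ on its unit tangent bundle.

Near an interior point of a side $e$, unfold the surface, and let $\iota$ be the reflection of position and direction in $e$. For $a=\varphi b$ supported near that point,
\[
\int\xi\cdot\partial_xa\,d\tilde\mu=\int\xi\cdot\partial_x(a+a\circ\iota)\,d\mu.
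\]
Choose $b$ so that both $b$ and $b\circ R_e$ are admissible. Over $e$, the function $a+a\circ\iota$ is invariant under $R_e$, so the integral vanishes by \eqref{law}. The right side of \eqref{law} also vanishes for $\varphi$ supported in $P$. By density, $\tilde\mu$ is invariant under the local geodesic flow.

Consider the vectors that never hit a vertex in the past, and hit one in the future at a time in $(n,n+1]$. For $n=0,1,\dots$ these sets are disjoint and have equal measure, so they are null. The same holds with time reversed. Therefore
\[
\mu=\mu_0+\sum_\beta m_\beta\,dt|_\beta.
\]
Here $\mu_0$ is invariant under the billiard flow and is carried by trajectories that never meet a vertex. The sum runs over the countably many oriented billiard trajectories $\beta$ from a vertex to a vertex, which we call \emph{connections}. The sides are among them. The measure $dt|_\beta$ is arc length and $m_\beta\ge0$. The lengths $|\beta|$ are bounded below, so $\sum m_\beta(1+|\beta|)<\infty$.

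\emph{Step 2: balance at a vertex.} The integral of $\xi\cdot\partial_xa$ along a piece of trajectory equals the final value of $a$, minus its initial value, plus the sum of $a(x,\xi)-a(x,R_e\xi)$ over the reflections. Apply this to each connection, and to $\mu_0$ over one unit of time. For $\mu_0$ the initial and final terms cancel.

Now let $\varphi$ tend boundedly and pointwise to the indicator of a vertex $V$. The number of reflections per unit time is bounded, so the terms from reflections away from vertices disappear by dominated convergence. From \eqref{law} we get
\[
\int b\,d(m^{\rm in}_V-m^{\rm out}_V)=\sum_{e\ni V}\int\bigl(b(\xi)-b(R_e\xi)\bigr)\,q_e(\{V\}\times d\xi)+\int b\varrho_V\,d\xi.
\]
Here $m_V^{\rm in}$ and $m_V^{\rm out}$ put mass $m_\beta$ at the direction of each connection arriving at $V$ and leaving $V$, respectively.

Fix $\xi_0\in S^1$. Take $b$ with values in $[0,1]$, symmetric about $\xi_0$ and equal to $1$ near it, and shrink its support to $\xi_0$. The term containing $\varrho_V$ tends to zero. If $\xi_0$ is parallel to $e$, the term containing $q_e$ vanishes identically. Otherwise dominated convergence applies to it. We obtain
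\begin{equation}\label{kirchhoff}
m_V^{\rm in}\{\xi_0\}+\sum_{e\ni V}q_e\{(V,R_e\xi_0)\}=m_V^{\rm out}\{\xi_0\}+\sum_{e\ni V}q_e\{(V,\xi_0)\}.
\end{equation}

\emph{Step 3: joining the connections.} Form a weighted directed graph with nodes $(V,\xi)$. Each connection with $m_\beta>0$ is an edge of weight $m_\beta$ from its initial vector to its final vector. Each atom $(V,\xi)$ of $q_e$ is an edge from $(V,\xi)$ to $(V,R_e\xi)$, weighted by its mass. Edges of the second kind are allowed reflections. By \eqref{kirchhoff}, inflow equals outflow at each node.

The total weight is finite. Indeed, let $W_n$ be the total weight of the reflection edges that do not end any chain of more than $n$ reflection edges. Then $W_0=0$ and $W_{n+1}\le W_n+\sum m_\beta$, and chains have bounded length by Lemma \ref{bounded}.

Run a Markov chain on the edges, choosing each outgoing edge with probability proportional to its weight. The normalized weights are stationary, and every path of the chain is a broken ray.

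Given a real continuous $a$, let $S_n$ be the integral of $a-M_P(a)$ along the first $n$ edges and let $t_n$ be the elapsed time. Almost surely $t_n\to\infty$, and $t_n/n$ has a finite limit. So $\limsup S_n/n\le0$ by the definition of $M_P$. Birkhoff's theorem gives $\ee S_1\le0$, that is,
\[
\sum_\beta m_\beta\int_\beta(a-M_P(a))\,dt\le0.
\]
Birkhoff's theorem for the flow gives $\int(a-M_P(a))\,d\mu_0\le0$. Adding the two inequalities proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{openthm}]
The set of $\gamma_0$ with the stated property is open. By Theorem \ref{classical}, it suffices to show that it contains every polygon $P$ with $M_P(\pm a_i)\le\pm\cL_P(a_i)+\e/2$ for all $i$.

If the property fails at $P$ for each $\kappa=1/k$, we obtain domains $\om_k\to P$ in $\cD$ and a quasimode sequence on them that violates the conclusion. Since $\cL_{\om_k}\to\cL_P$, some semiclassical measure has $|\int a_i\,d\mu-\cL_P(a_i)|\ge\e$ for some $i$. By Section \ref{deform}, this contradicts Theorem \ref{stable}.
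\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Choose real $a_1,a_2,\dots\in C_c^\infty(\rr^4)$ that are uniformly dense in the real functions of $C_0(\rr^4)$. Apply Theorem \ref{openthm} to $a_1,\dots,a_J$ with $\e=1/J$, and intersect the resulting open dense sets over $J$. For $\gamma$ in the intersection, every semiclassical measure of a quasimode sequence on $\om_\gamma$ agrees with $\cL_{\om_\gamma}$ on all the $a_i$. So it equals $\cL_{\om_\gamma}$.

Eigenfunctions of $-\Delta+W$ with eigenvalues $h_k^{-2}$ satisfy \eqref{quasi} with error $O(h_k^2)$. Let $\chi\in C_c^\infty(\rr^2\setminus\{0\})$ equal $1$ near $S^1$. Since $\cL_{\om_\gamma}$ has mass one, $\|u_k-\chi(h_kD)u_k\|\to0$. Finally, $A\chi(hD)$ is a semiclassical operator with principal symbol $\sigma(A)\chi$. This proves the corollary.
\end{proof}

\appendix
\section{A balance law near a polygon}\label{app}
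We prove Theorem \ref{balance}. We pass to subsequences freely and often drop the index $k$. Inner products are linear in the first argument. Rescale to wavelength one by putting
\[
U=h^{-1}\Phi_k(P),\qquad v(x)=h^{1/2}u_k(hx),\qquad V_k=h^{-1}\Phi_k(V).
\]
Each side $e$ becomes an arc of $\partial U$ that is a graph over the direction of $e$, with Lipschitz constant tending to zero. For large $k$, $U$ is a Lipschitz domain. Let $r=1_U(\Delta+1)v$ and $f=\partial_nv$. Then
\begin{equation}\label{scaled}
h\|v\|^2=1,\qquad h\|\nabla v\|^2\to1,\qquad\|r\|=o(h^{1/2}),
\end{equation}
and on the whole plane $(\Delta+1)v=r-f\,dS$, where $dS$ is arc length on $\partial U$.

\subsection{A priori bounds}
The second estimate below is of Morawetz type; compare \cite{PV}.

\begin{lmm}\label{apriori}
For all large $k$, all $z\in\rr^2$ and all $R\ge1$,
\[
\int_{\partial U}|f|^2dS\le C,\qquad\int_{B(z,R)}(|v|^2+|\nabla v|^2)\le CR.
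\]
\end{lmm}
\begin{proof}
Adjacent normals are not opposite. So there is a smooth compactly supported field $X_0$ with $X_0\cdot n_e\ge1$ on each side $e$. The field $X(x)=X_0(hx)$ has $X\cdot n\ge1/2$ on $\partial U$ for large $k$. The first bound follows from \eqref{rellich} and \eqref{scaled}.

Let $Q=\sup_{R\ge R_0}R^{-1}\int_{B(z,R)}|v|^2$, which is finite. For $R\ge R_0$, use \eqref{rellich} with $X=\nabla(R^2+|x-z|^2)^{1/2}$. This field is bounded by $1$. Its derivative is nonnegative everywhere and at least $c/R$ on $B(z,2R)$. Also $|\Delta\dv X|\le C(R+|x-z|)^{-3}$. Hence
\[
R^{-1}\int_{B(z,2R)}|\nabla v|^2\le C+CQR^{-2}.
\]
Testing the equation against $v$ times a cutoff at scale $R$ gives
\[
\int_{B(z,R)}|v|^2\le\int_{B(z,2R)}|\nabla v|^2+CQR^{-1}+C.
\]
Thus $Q\le C+CQR_0^{-2}$. Taking $R_0$ large proves the second bound.
\end{proof}

By the trace theorem for Lipschitz graphs, $(\Delta+1)v$ is bounded in $H^{-1}(\rr^2)$, whereas $\|v\|\to\infty$. Together with \eqref{scaled}, this shows that $\mu$ is a probability measure on $\overline P\times S^1$. By Lemma \ref{apriori}, it gives mass at most $Ct$ to a disc of radius $t$. In particular it does not charge the vertices.

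\subsection{The limit at a vertex}
By Lemma \ref{apriori}, we may assume that $v(V_k+\cdot)$ converges in $L^2_{\rm loc}$ to a function $v_V\in H^1_{\rm loc}(\rr^2)$. It solves $(\Delta+1)v_V=0$ in the infinite sector tangent to $P$ at $V$ and vanishes outside that sector. It also satisfies $\int_{B(0,R)}|v_V|^2\le CR$. In polar coordinates $(t,\theta)$, with $\alpha$ the angle of the sector,
\[
v_V=\sum_{n\ge1}c_nJ_{n\pi/\alpha}(t)\sin(n\pi\theta/\alpha).
\]
For each fixed $\nu$, $R^{-1}\int_0^RJ_\nu(t)^2t\,dt\to1/\pi$. So $\sum|c_n|^2<\infty$ by Fatou's lemma. Weber's integral \cite[\S13.31]{Wa} and the inequality $I_\nu\le I_0$ for the modified Bessel functions give
\[
\int_0^\infty e^{-t^2/R^2}J_\nu(t)^2t\,dt=\tfrac12R^2e^{-R^2/2}I_\nu(R^2/2)\le CR
\]
uniformly in $\nu\ge0$. This controls the tail of the series uniformly in $R$. Applying the large argument asymptotics of $J_\nu$ to its partial sums, we find $g_\pm\in L^2(S^1)$ such that
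\begin{equation}\label{far}
R^{1/2}v_V(Rx)-|x|^{-1/2}\sum_\pm g_\pm(x/|x|)e^{\pm iR|x|}\to0\quad\text{in }L^2(B(0,2))
\end{equation}
as $R\to\infty$.

From now on let $R=R_k\to\infty$ so slowly that $hR\to0$ and that $v(V_k+\cdot)-v_V\to0$ in $L^2(B(0,2R))$ for each $V$. By \eqref{far}, the functions $R^{1/2}v(V_k+Rx)$ on $B(0,2)$ have, with semiclassical parameter $1/R$, the semiclassical measure
\begin{equation}\label{omega}
\omega_V=\sum_\pm|g_\pm(x/|x|)|^2\,\frac{dx}{|x|}\otimes\delta_{\xi=\pm x/|x|}.
\end{equation}

\subsection{Localization}
Choose a real $\chi\in C_c^\infty(B(0,2))$ that equals $1$ on $B(0,1)$, with $0\le\chi\le1$ and $(1-\chi^2)^{1/2}$ smooth. Put $\chi_V(x)=\chi((x-V_k)/R)$.

For each side $e$ take a thin rhombus with diagonal $e$ that meets $\partial P$ only in $e$. Take a function supported in it, equal to $1$ on a thinner such rhombus, whose derivatives of order $l$ are $O(d^{-l})$ at distance $d$ from the ends of $e$. Transport this function by the direct similarity that takes the ends of $e$ to the ends of the corresponding arc of $\partial U$. Call the result $\zeta_e$.

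The Lipschitz constant of $\Phi_k-\mathrm{id}$ tends to zero. So for large $k$, and away from the vertices, $\zeta_e$ equals $1$ on its own arc and $0$ on the other arcs. Put $\psi_e=\zeta_e\prod_V(1-\chi_V^2)^{1/2}$. Then
\begin{equation}\label{partition}
\sum_V\chi_V^2+\sum_e\psi_e^2=1\quad\text{on }\partial U.
\end{equation}

Let $\varphi$ be smooth and real, and bounded with all its derivatives. Write $\varphi_h(x)=\varphi(hx)$. Let $\psi$ be any of $\varphi_h$, $\varphi_h\chi_V$ and $\varphi_h\psi_e$. Then
\[
|\nabla\psi|+|\Delta\psi|\le C\vartheta,\qquad\vartheta(x)=h+\sum_V(R+|x-V_k|)^{-1}.
\]
Lemma \ref{apriori} and \eqref{scaled} give $\|\vartheta v\|^2+\|\vartheta\nabla v\|^2\le C(h+R^{-1})$. Consequently
\begin{equation}\label{source}
(\Delta+1)(\psi v)=g_\psi-\psi f\,dS,\qquad g_\psi=\psi r+[\Delta,\psi]v,\qquad\|g_\psi\|\to0.
\end{equation}

Extend the admissible function $b$ to a real element of $C_c^\infty(\rr^2)$, and define
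\[
\mathcal J(\psi)=\im\la b(D)(\psi v),g_\psi\ra.
\]
The pairing of $b(D)(\psi v)$ with $(\Delta+1)(\psi v)$ is real. Therefore
\begin{equation}\label{flux}
\mathcal J(\psi)=\im\int_{\partial U}\psi\bar f\,b(D)(\psi v)\,dS=\im\int_{\partial U}\psi^2\bar f\,b(D)v\,dS+o(1).
\end{equation}
For the last step, note that the kernel of $[b(D),\psi]$ is bounded by $C(1+|x-y|)^{-4}\vartheta(y)$. Schur's test then gives $\|[b(D),\psi]v\|_{L^2(\partial U)}\le C\|\vartheta v\|\to0$. By \eqref{partition} and \eqref{flux},
\begin{equation}\label{sum}
\mathcal J(\varphi_h)=\sum_V\mathcal J(\varphi_h\chi_V)+\sum_e\mathcal J(\varphi_h\psi_e)+o(1).
\end{equation}

By \eqref{scaled} and the definition of $\mu$,
\begin{equation}\label{bulk}
\mathcal J(\varphi_h)=2\im\la b(hD)(\varphi u_k),\nabla\varphi\cdot h\nabla u_k\ra+o(1)\to-\int b\,\xi\cdot\nabla(\varphi^2)\,d\mu.
\end{equation}
The same computation at scale $R$, using \eqref{omega}, gives
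\begin{equation}\label{vertex}
\mathcal J(\varphi_h\chi_V)\to-\varphi(V)^2\int b\,\xi\cdot\nabla(\chi^2)\,d\omega_V=-\varphi(V)^2\int_{S^1}b\varrho_V\,d\xi,
\end{equation}
where $\varrho_V(\xi)=|g_-(-\xi)|^2-|g_+(\xi)|^2$ belongs to $L^1(S^1)$.

\subsection{The contribution of a side}
Choose coordinates in which $n_e=(0,-1)$. Put $\psi=\varphi_h\psi_e$, $w=\psi v$, $g=g_\psi$ and $F=\psi f$. Extend the arc corresponding to $e$ to a graph $\Sigma$ over the whole $x_1$-axis, with Lipschitz constant $\delta_k\to0$. Then $w$ and $g$ have compact support on or above $\Sigma$, and $F$ is supported on $\Sigma$.

Regard $\psi_ef$ as a function of $x_1$. It is bounded in $L^2(\rr)$. After unitary rescaling by $h$, it has a semiclassical measure $\nu_e$ on $e\times\rr$. Thus, for $m\in C_c^\infty(\rr)$,
\begin{equation}\label{nue}
\la m(D_1)F,F\ra_{L^2(\rr)}\to\int\varphi(x)^2m(\tau)\,d\nu_e(x,\tau).
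\end{equation}

\begin{lmm}\label{side}
With $\varkappa=\sqrt{1-\tau^2}$,
\[
\mathcal J(\varphi_h\psi_e)\to-\int_{|\tau|<1}\varphi(x)^2\,\frac{b(\tau,-\varkappa)-b(\tau,\varkappa)}{4\varkappa}\,d\nu_e(x,\tau).
\]
\end{lmm}
\begin{proof}
Let $\tilde b$ be smooth, of at most linear growth, and equal to $b$ on $S^1$. Then $b-\tilde b$ is $1-|\xi|^2$ times a function that is $O((1+|\xi|)^{-1})$. By \eqref{source}, $(b-\tilde b)(D)w$ is bounded in $L^2$. Since $\|g\|\to0$, replacing $b$ by $\tilde b$ changes $\im\la b(D)w,g\ra$ by $o(1)$.

On $S^1$ we can write $b=c_0+c_1\xi_1+b_1$, where $b_1$ vanishes at $(\pm1,0)$. The constant contributes nothing, since $\im\la w,g\ra=0$. By \eqref{rellich} with the constant field $(1,0)$,
\begin{equation}\label{momentum}
\im\la D_1w,g\ra=-\frac12\int_\Sigma n_1|F|^2dS=O(\delta_k).
\end{equation}
Near $(\pm1,0)$ the function $b_1$ equals $c_1(\pm1-\xi_1)$. So on $S^1$ it is a sum of a smooth function that vanishes near $(\pm1,0)$ and multiples of the two functions
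\[
b_\pm(\xi)=(1\mp\xi_1)\,\beta_\pm(\xi)^2.
\]
Here $\beta_\pm$ is a real cutoff that is even in $\xi_2$, equals $1$ near $(\pm1,0)$, and is supported in an arbitrarily small neighbourhood of that point. We treat these two kinds of terms in turn.

\emph{Step 1: symbols that vanish near the glancing directions.} Suppose that $b$ vanishes near $(\pm1,0)$. Choose its extension to be supported in $\{|\xi_1|\le1-c\}$. Define
\[
\check b(\tau,t)=\frac1{2\pi}\int e^{it\xi_2}b(\tau,\xi_2)\,d\xi_2,
\]
\[
E(y)=\frac1{2\pi}\int e^{iy_1\tau}\int_{-\infty}^{y_2}\frac{\sin\varkappa(y_2-t)}{\varkappa}\,\check b(\tau,t)\,dt\,d\tau.
\]
Then $(\Delta+1)E$ is the convolution kernel of $b(D)$. As $w$ has compact support,
\[
b(D)w=E*g-E*(F\,dS).
\]

For some $c_2>0$, both $E$ and $\nabla E$ decay faster than any power of $|y|$ in the region $y_2\le c_2|y_1|$. Indeed, the part $|t|\ge c_2|y|$ of the integral is negligible because $\check b$ is a Schwartz function. On the remaining part $0\le y_2-t\le2c_2|y|$. There the phases $y_1\tau\pm\varkappa(y_2-t)$ have $\tau$-derivative of size at least $|y|/2$, and we integrate by parts.

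If $x\in\Sigma$ and $x'$ is on or above $\Sigma$, then $x-x'$ lies in this region for large $k$. By Schur's test, $\|E*g\|_{L^2(\Sigma)}\le C\|g\|\to0$. For $x,x'\in\Sigma$ we also have
\[
E(x-x')=E(x_1-x_1',0)+O\bigl(\delta_k(1+|x_1-x_1'|)^{-2}\bigr).
\]
The first equality in \eqref{flux} now gives $\mathcal J(\psi)=-\im\la m(D_1)F,F\ra+o(1)$, where
\[
m(\tau)=-\int_{-\infty}^0\frac{\sin\varkappa t}{\varkappa}\,\check b(\tau,t)\,dt.
\]
Since $b$ is real, the conjugate of $\check b(\tau,t)$ is $\check b(\tau,-t)$. Hence
\[
\im m(\tau)=-\frac1{2i}\int_\rr\frac{\sin\varkappa t}{\varkappa}\,\check b(\tau,t)\,dt=\frac{b(\tau,-\varkappa)-b(\tau,\varkappa)}{4\varkappa}.
\]
By \eqref{nue}, the stated formula holds for every smooth $b$ that vanishes near $(\pm1,0)$. In particular such a $b$ contributes nothing if it is even in $\xi_2$.

\emph{Step 2: the symbols $b_\pm$.} We must show that these contribute nothing. By Step 1, their limiting contributions do not depend on the choice of $\beta_\pm$. On $S^1$ we have $1\mp\xi_1=\xi_2^2/(1\pm\xi_1)$ on the support of $\beta_\pm$. Choose a smooth real function $\phi(\xi_1)$ with compact support that equals $1/(1\pm\xi_1)$ near $\xi_1=\pm1$ and vanishes near $\xi_1=\mp1$. By Step 1, it suffices to treat the symbol $\xi_2^2\phi(\xi_1)$ on $S^1$.

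Let $p_0(\xi)$ be real, smooth and compactly supported, and equal to $\phi(\xi_1)$ near $S^1$. We need to prove that
\begin{equation}\label{glance}
\im\la D_2^2p_0(D)w,g\ra\to0.
\end{equation}
We use an angular cutoff. For small $\e>0$, let $b^\e=\xi_2^2\,p_0(\xi)\,\chi_0(\xi_2/\e)$, where $\chi_0\in C_c^\infty(\rr)$ is real, even, and equal to $1$ near $0$. By Step 1, the left side of \eqref{glance} equals $\im\la b^\e(D)w,g\ra+o(1)$ for every fixed $\e$. By \eqref{flux}, it is therefore enough to show that
\begin{equation}\label{small}
\lim_{\e\to0}\ \limsup_{k\to\infty}\ \bigl|\im\la b^\e(D)w,g\ra\bigr|=0.
\end{equation}

The term $\psi r$ in $g$ contributes $o(1)$, by \eqref{scaled}. The term $(\Delta\psi)v$ also contributes $o(1)$. To see this, use $|\Delta\psi|\le C\vartheta^2$ and the fact that $b^\e(D)$ is bounded on the space with norm $\|\vartheta\,\cdot\|$. We are left with $2\im\la b^\e(D)w,\nabla\psi\cdot\nabla v\ra$. Split $\nabla\psi$ into three parts, according to which factor of $\psi=\varphi_h\zeta_e\prod_V(1-\chi_V^2)^{1/2}$ is differentiated.

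For the first and third factors we have
\[
\|w\|\,\|\nabla\varphi_h\cdot\nabla v\|\le C,\qquad R^{-1}\|v\|_{L^2(B(V_k,3R))}\|\nabla v\|_{L^2(B(V_k,2R))}\le C.
\]
The kernel of $b^\e(D)$ decays rapidly and $\sup|b^\e|\le C\e^2$. So these two parts contribute at most $C\e^2+o(1)$.

For the second factor, fix a small $d>0$. The region at distance more than $d/h$ from the vertices contributes at most $C_d\e^2+o(1)$, in the same way. Within distance $d/h$ of an end $V_k$, and outside $B(V_k,R)$, the gradient $\nabla\zeta_e$ is $O(|x-V_k|^{-1})$. It is supported in a cone $\Lambda$ with apex $V_k$ that stays away from the horizontal directions.

Apply \eqref{rellich} with $X=\nabla(1+|x-V_k|^2)^{1/2}$. By Lemma \ref{apriori}, all terms other than the one containing the derivative of $X$ are bounded. This gives the Morawetz bound
\begin{equation}\label{angular}
\int_{|x-V_k|\ge1}\frac{|\nabla_{\rm ang}v|^2}{|x-V_k|}\,dx\le C,
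\end{equation}
where $\nabla_{\rm ang}$ is the component of the gradient orthogonal to $x-V_k$.

Cover $\Lambda$ by dyadic pieces at distances $L=2^lR\le d/h$ from $V_k$, and let $\Lambda_L$ be slightly enlarged pieces. For small $\e$, the support of $b^\e$ may be taken close to $(\pm1,0)$. So the symbol of $\nabla_{\rm ang}$ is bounded away from zero on $\Lambda_L\times\operatorname{supp}b^\e$, uniformly in $\e$. On each piece use the semiclassical calculus with parameter $1/L$, and factor $\nabla_{\rm ang}$ out of both sides of the quadratic form. The principal symbol of the remaining operator is $O(\e^2/L)$. The contribution of the piece is thus at most
\[
C\e^2L^{-1}\int_{\Lambda_L}|\nabla_{\rm ang}v|^2+C_\e L^{-1},
\]
where the error term is estimated by Lemma \ref{apriori}. Summing over $L$ and using \eqref{angular} gives $C\e^2+C_\e/R$. This proves \eqref{small}, and with it the lemma.
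\end{proof}

\begin{proof}[Proof of Theorem \ref{balance}]
Let $q_e$ be the image of $1_{|\tau|<1}(4\varkappa)^{-1}\nu_e$ under the map $(x,\tau)\mapsto(x,(\tau,-\varkappa))$. This is a positive Radon measure on $e\times\{\xi\cdot n_e>0\}$. Neither $q_e$ nor $\varrho_V$ depends on $\varphi$ or $b$. Inserting \eqref{bulk}, \eqref{vertex} and Lemma \ref{side} into \eqref{sum} gives \eqref{law} for $a=\varphi^2b$. The general case follows from $4\varphi=(\varphi+1)^2-(\varphi-1)^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{An} N. Anantharaman, Entropy and the localization of eigenfunctions, \emph{Ann. of Math.} 168 (2008).
\bibitem{BW} D. Baskin and J. Wunsch, Resolvent estimates and local decay of waves on conic manifolds, \emph{J. Differential Geom.} 95 (2013).
\bibitem{BDL} N. Burq, B. Dehman and J. Le Rousseau, Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold, \emph{Anal. PDE} 17 (2024).
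\bibitem{CG} S. Chatterjee and J. Galkowski, Arbitrarily small perturbations of Dirichlet Laplacians are quantum unique ergodic, \emph{J. Spectr. Theory} 8 (2018).
\bibitem{CT} J. Cheeger and M. Taylor, On the diffraction of waves by conical singularities I, \emph{Comm. Pure Appl. Math.} 35 (1982).
\bibitem{CdV} Y. Colin de Verdi\`ere, Ergodicit\'e et fonctions propres du laplacien, \emph{Comm. Math. Phys.} 102 (1985).
\bibitem{CPSV} F. Comets, S. Popov, G. Sch\"utz and M. Vachkovskaia, Billiards in a general domain with random reflections, \emph{Arch. Ration. Mech. Anal.} 191 (2009).
\bibitem{CD} M. Costabel and M. Dauge, Un r\'esultat de densit\'e pour les \'equations de Maxwell r\'egularis\'ees dans un domaine lipschitzien, \emph{C. R. Acad. Sci. Paris} 327 (1998).
\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in \emph{Infinite and Finite Sets}, North-Holland, 1975.
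\bibitem{Fe} R. Feres, Random walks derived from billiards, in \emph{Dynamics, Ergodic Theory, and Geometry}, MSRI Publ. 54, 2007.
\bibitem{Fo} G. Forni, Existence of a periodic orbit for billiards in polygons, arXiv:2606.10102.
\bibitem{GL} P. G\'erard and \'E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, \emph{Duke Math. J.} 71 (1993).
\bibitem{Ha} A. Hassell, Ergodic billiards that are not quantum unique ergodic, \emph{Ann. of Math.} 171 (2010).
\bibitem{HHM} A. Hassell, L. Hillairet and J. Marzuola, Eigenfunction concentration for polygonal billiards, \emph{Comm. Partial Differential Equations} 34 (2009).
\bibitem{Hi} P. Hintz, Semiclassical propagation through cone points, arXiv:2101.01008.
\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, Ergodicity of billiard flows and quadratic differentials, \emph{Ann. of Math.} 124 (1986).
\bibitem{Li} E. Lindenstrauss, Invariant measures and arithmetic quantum unique ergodicity, \emph{Ann. of Math.} 163 (2006).
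\bibitem{MR1} J. Marklof and Z. Rudnick, Quantum unique ergodicity for parabolic maps, \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem{MR2} J. Marklof and Z. Rudnick, Almost all eigenfunctions of a rational polygon are uniformly distributed, \emph{J. Spectr. Theory} 2 (2012).
\bibitem{MoR} L. Morin and G. Rivi\`ere, Quantum unique ergodicity for magnetic Laplacians on $\mathbb{T}^2$, arXiv:2411.18449.
\bibitem{Ne} J. Ne\v{c}as, \emph{Direct Methods in the Theory of Elliptic Equations}, Springer, 2012.
\bibitem{No} S. Nonnenmacher, Quantum ergodicity and semiclassical measures: mathematical results, arXiv:2606.12098.
\bibitem{OA} OpenAI, Ergodicity of triangular billiards with an irrational angle, preprint, 2026, github.com/openai/math.
\bibitem{PV} B. Perthame and L. Vega, Morrey--Campanato estimates for Helmholtz equations, \emph{J. Funct. Anal.} 164 (1999).
\bibitem{RS} Z. Rudnick and P. Sarnak, The behaviour of eigenstates of arithmetic hyperbolic manifolds, \emph{Comm. Math. Phys.} 161 (1994).
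\bibitem{Sa} P. Sarnak, Recent progress on the quantum unique ergodicity conjecture, \emph{Bull. Amer. Math. Soc.} 48 (2011).
\bibitem{Sh} A. I. Shnirelman, Ergodic properties of eigenfunctions, \emph{Uspekhi Mat. Nauk} 29 (1974).
\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge, 1944.
\bibitem{Ze} S. Zelditch, Uniform distribution of eigenfunctions on compact hyperbolic surfaces, \emph{Duke Math. J.} 55 (1987).
\bibitem{ZZ} S. Zelditch and M. Zworski, Ergodicity of eigenfunctions for ergodic billiards, \emph{Comm. Math. Phys.} 175 (1996).
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
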